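\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\dk}{\,\frac{dk}{(2\pi)^3}}
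\newcommand{\dpp}{\,\frac{dp}{(2\pi)^3}}
\newcommand{\inn}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The Debye--H\"uckel Law of the Quantum Electron Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper studies the three-dimensional electron gas (jellium) at positive temperature, in the thermodynamic limit and with the exact Coulomb interaction. We prove that at weak coupling the first correction to the free energy after the exchange term is the \emph{Debye--H\"uckel term} $-\ka^3/(12\pi\beta)$, where $\ka^{-1}$ is the screening length of the Fermi gas. This term was predicted in the 1950s by summing ring diagrams. Our estimate has an explicit power-law remainder and covers both the high-density and the low-density limit. We also show that the static structure factor takes the Debye form at wave numbers of order $\ka$. The proof rests on a \emph{second-order concentration inequality} for determinantal point processes, which plays the role of the inequality for independent particles in the entropy method of Lim and Zhang \cite{LZ}.
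\end{abstract}
\maketitle

\section{Introduction}

Systems of charged particles are the basic models of metals, plasmas, electrolytes and stellar matter. Their characteristic property is \emph{screening}: the particles arrange themselves so as to cancel the long-range field of each charge. Screening is a collective effect, and it is not captured by any finite order of perturbation theory. Its simplest thermodynamic trace is a term of order $3/2$ in the coupling constant, found for classical electrolytes by Debye and H\"uckel \cite{DH}.

The standard quantum example is the \emph{electron gas}, or \emph{jellium}. It consists of fermions in a box $\La\subset\R^3$, moving in a uniform background of opposite charge and density $\varrho$. With coupling constant $\alpha>0$, the Hamiltonian of $n$ particles is
\begin{equation}\label{eq:H}
H=-\sum_{i=1}^n\Delta_i+\alpha\Bigg[\sum_{i<j}\frac1{|x_i-x_j|}-\sum_{i=1}^n\int_\La\frac{\varrho\,dy}{|x_i-y|}+\frac12\iint_{\La^2}\frac{\varrho^2\,dx\,dy}{|x-y|}\Bigg].
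\end{equation}
Lieb and Narnhofer \cite{LN} proved that the free energy per unit volume at inverse temperature $\beta$ has a thermodynamic limit $f(\beta,\varrho,\alpha)$. The model has two dimensionless parameters, the degeneracy $\beta\varrho^{2/3}$ and the coupling
\[
t:=\beta\alpha\varrho^{1/3}.
\]
For small $t$, first-order perturbation theory adds the exchange energy $-\alpha e_{\rm x}$ to the free energy $f_0$ of the ideal gas. The second order diverges. Summing the most divergent diagrams, as in the works of Montroll--Ward, Vedenov--Larkin and DeWitt \cite{MW,VL,DeW}, gives the prediction
\begin{equation}\label{eq:pred}
f=f_0-\alpha e_{\rm x}-\frac{\ka^3}{12\pi\beta}\,(1+o(1)),\qquad \ka^2=4\pi\alpha\frac{\partial\varrho}{\partial\mu},
\end{equation}
where $\mu$ is the chemical potential of the ideal gas. In units of $\varrho/\beta$, the last term has order $t^{3/2}$. It is the leading correlation effect at positive temperature, as the Gell-Mann--Brueckner term \cite{GB} is in the ground state.

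For classical Coulomb systems, Debye screening was established by Brydges and Federbush \cite{BF} and, for jellium, by Imbrie \cite{Imb}. Kennedy \cite{Ken} justified the Debye--H\"uckel theory of charge-symmetric systems, and Fontaine \cite{Fon} obtained it as a combined classical and mean-field limit of charge-symmetric quantum systems with Boltzmann statistics. We refer to \cite{BM} for a review, which includes the formal expansions for quantum plasmas. For fermions in a mean-field scaling, where the volume stays fixed, the leading order of the free energy is known \cite{LMT}, and so is the correlation energy of the ground state \cite{BNPSS,CHN}.

For the electron gas in the thermodynamic limit, the rigorous expansions known to us stop at the exchange term. It was derived at zero temperature by Graf and Solovej \cite{GSo}, building on work of Bach \cite{Bach}, and at positive temperature by Seiringer \cite{Sei}. The latter is the closest earlier work. It bounds correlations by the relative entropy with respect to the ideal gas and shows that, for $\beta\varrho^{2/3}$ in a compact subset of $(0,\infty)$,
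\[
\beta f=\beta f_0-\beta\alpha e_{\rm x}+O\big(\varrho\, t^{1+1/48}\big).
\]
This remainder is much larger than the last term of \eqref{eq:pred}.

The objective of the present paper is to prove \eqref{eq:pred}. Assuming only an upper bound on $\beta\varrho^{2/3}$, we show that
\[
\beta f=\beta f_0-\beta\alpha e_{\rm x}-\frac{\ka^3}{12\pi}+O\big(\varrho\,t^{3/2+1/12}\big).
\]
We also prove that, in an averaged sense, charge fluctuations with wave vector $k$ of order $\ka$ are reduced by the Debye factor $|k|^2/(|k|^2+\ka^2)$. No cutoff of the interaction and no charge symmetry is used. To the best of our knowledge, these are the first results of this kind for the electron gas.

Our approach is inspired by the entropy method for mean-field limits of Jabin and Wang \cite{JW}, in the form given to it by Lim and Zhang \cite{LZ}. In \cite{LZ}, the data processing inequality and Gibbs' variational principle reduce an entropy estimate to an exponential integral. The function $F$ in the exponent has no first-order part, and the Hilbert--Schmidt norm of its second differences is of order one. The concentration inequality of G\"otze and Sambale \cite{GSa} then gives
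\begin{equation}\label{eq:LZ}
\int e^{c|F|}\,d\rho^{\otimes N}\le 2
\end{equation}
uniformly in the number $N$ of particles. This is the precision at which \eqref{eq:pred} becomes visible: a cube of side $\ka^{-1}$ contains about $t^{-3/2}$ particles, while the Debye--H\"uckel term contributes only $1/(12\pi)$ per cube to the logarithm of the partition function.

The key difference lies in the reference law. The positions in an ideal Fermi gas form a determinantal point process, so neither \eqref{eq:LZ} nor the quantum estimates for tensor powers in \cite{GLW} apply. We also need a bound that is proportional to the volume and quadratic in the interaction. For a pair functional $F_U$ whose first difference has mean zero and whose second difference is a kernel $U\ge0$, we prove
\begin{equation}\label{eq:conc-intro}
\log\E\,e^{-F_U}\le C\iint U(x,y)^2\rho(x)\rho(y)\,dx\,dy
\end{equation}
for every Hermitian determinantal process with intensity $\rho$, provided $\sup_x\int U(x,y)\rho(y)\,dy$ is small. This inequality lets us discard the short-range part of the interaction and cut the rest into boxes, without localizing the kinetic energy. A Gaussian integral in each box then gives the lower bound in \eqref{eq:pred}. For the upper bound, we write the ideal gas exactly as an average of quasi-free states over independent classical variables, and we introduce the Debye correlations in those variables.

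\medskip
\emph{Organization.} Section \ref{sec:main} sets up the model and states the main results. Section \ref{sec:upper} proves the upper bound on the free energy. Section \ref{sec:lower} proves the lower bound and the main theorems, with the proof of \eqref{eq:conc-intro} deferred to Section \ref{sec:conc}. Section \ref{sec:cases} treats the limits of high and low density. The appendix contains the proofs of the preliminary propositions.

\section{Settings and Main Results}\label{sec:main}

We first fix the notation. Sections \ref{sec:qf} and \ref{sec:ideal} collect preliminary material on quasi-free states and on the ideal gas. The main results, Theorems \ref{thm:main} and \ref{thm:screen}, are stated in Sections \ref{sec:fe} and \ref{sec:screen}.

\subsection{Settings and notations}
Fix the number $q\ge1$ of spin states and let $\La=(0,L)^3$. We work in the fermionic Fock space over $L^2(\La;\mathbb C^q)$, and $\dG$ denotes second quantization. The operator $H$ acts on the $n$-particle sector by \eqref{eq:H}, with Dirichlet boundary conditions. For states $\Gamma,\Gamma'$ we write
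\[
S(\Gamma)=-\Tr\Gamma\log\Gamma,\qquad \cH(\Gamma\|\Gamma')=\Tr\Gamma(\log\Gamma-\log\Gamma'),
\]
and we use $\cH$ also for the relative entropy of probability measures.

The Fourier transform is $\hat U(k)=\int U(x)e^{-ik\cdot x}dx$, with inverse $U\mapsto\check U$. We set
\[
V(x)=\frac1{|x|},\qquad \hat V(k)=\frac{4\pi}{|k|^2},\qquad \tau_\ell(x)=\prod_{i=1}^3\Big(1-\frac{|x^{(i)}|}{\ell}\Big)_+ ,
\]
where $x^{(i)}$ are the coordinates of $x$. The \emph{charge} of a configuration $x_1,\dots,x_n\in\La$ is the signed measure $\xi=\sum_i\delta_{x_i}-\varrho1_\La dx$. For an even function $U$, put
\[
\inn{\xi,U\xi}=\iint U(x-y)\,d\xi(x)d\xi(y),\qquad W_U=\frac12\iint_{x\ne y}U(x-y)\,d\xi(x)d\xi(y).
\]
The bracket in \eqref{eq:H} is $W_V$. For bounded continuous $U$ and distinct points, we have $W_U=\frac12\inn{\xi,U\xi}-\frac12U(0)n$.

\subsection{Quasi-free states and determinantal processes}\label{sec:qf}
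We refer to \cite{BLS,HKPV} for the facts recalled here. Let $\Pi$ be a Polish space with a finite measure $\nu$; our example is $\La\times\{1,\dots,q\}$. Let $\ga=\sum_j\lambda_j|u_j\rangle\langle u_j|$ be the spectral decomposition of a trace class operator on $L^2(\nu)$ with $0\le\ga\le1$. Its kernel is $\ga(x,y)=\sum_j\lambda_ju_j(x)\overline{u_j(y)}$, and $\rho_\ga(x)=\ga(x,x)$.

\begin{definition}
The \emph{quasi-free state} $G(\ga)$ is the state commuting with the particle number for which
\begin{equation}\label{eq:wick}
\Tr\big[G(\ga)\,a^*(f_1)\cdots a^*(f_k)a(g_k)\cdots a(g_1)\big]=\det\big(\inn{g_i,\ga f_j}\big)_{i,j\le k}.
\end{equation}
The law of the particle positions in this state is the \emph{determinantal process} $\PP_\ga$, with expectation $\E_\ga$. Its correlation functions are $\det(\ga(x_i,x_j))$.
\end{definition}

The entropy of $G(\ga)$ is $\Tr\mathsf s(\ga)$, where $\mathsf s(u)=-u\log u-(1-u)\log(1-u)$. Up to a constant, $\log G(\ga)$ is a one-body operator. Hence, if $\Tr\mathsf s(\ga)<\infty$, every state $\Gamma$ with one-particle density matrix $\ga$ satisfies
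\begin{equation}\label{eq:ent-id}
S(\Gamma)=\Tr\mathsf s(\ga)-\cH(\Gamma\|G(\ga)).
\end{equation}
The next two propositions are elementary and are proved in the appendix.

\begin{proposition}\label{prop:det}
Let $g,\phi$ be real measurable functions on $\Pi$, with $|g|\le1$. Then
\begin{align}
\log\E_\ga\exp\Big(\sum_ig(x_i)-\int g\rho_\ga\,d\nu\Big)&\le\int g^2\rho_\ga\,d\nu,\label{eq:lin}\\
\Big|\E_\ga\exp\Big(i\sum_j\phi(x_j)\Big)\Big|&\le\exp\Big(-\int(1-\cos\phi)\,\rho_{\ga-\ga^2}\,d\nu\Big).\label{eq:char}
\end{align}
\end{proposition}

\begin{proposition}[Berezin's inequality]\label{prop:ber}
Let $A$ be bounded and self-adjoint, and let $\Phi$ be continuous and convex on an interval containing its spectrum. Let $T$ be an isometry or, if $\Phi(0)=0$, a contraction. If $T^*AT$ has an orthonormal eigenbasis, then $\Tr\Phi(T^*AT)\le\Tr T^*\Phi(A)T$ whenever both traces are defined.
\end{proposition}

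\subsection{The ideal Fermi gas}\label{sec:ideal}
Given $\beta,\varrho>0$, let $\om(p)=(1+e^{\beta(|p|^2-\mu)})^{-1}$, where $\mu$ is determined by $q\int\om\dpp=\varrho$. Define
\begin{align*}
\beta f_0&=q\int\big(\beta|p|^2\om-\mathsf s(\om)\big)\dpp=\beta\mu\varrho-q\int\log\big(1+e^{-\beta(|p|^2-\mu)}\big)\dpp,\\
\eta(x)&=q|\check\om(x)|^2,\qquad e_{\rm x}=\frac12\int\frac{\eta(x)}{|x|}\,dx,\\
\chi&=q\int\om(1-\om)\dpp=\frac1\beta\frac{\partial\varrho}{\partial\mu},\qquad \ka^2=4\pi\beta\alpha\chi .
\end{align*}
In the box, let $\Delta_\La$ be the Dirichlet Laplacian and $\Xi_L=\Tr e^{-\beta\dG(-\Delta_\La-\mu)}$. The corresponding Gibbs state is $G(\om_L)$ with $\om_L=(1+e^{\beta(-\Delta_\La-\mu)})^{-1}$. We denote by $\rho_L(x)$, $\chi_L(x)$ and $\eta_L(x,y)$ the sums over spins of $\rho_{\om_L}$, $\rho_{\om_L-\om_L^2}$ and $|\om_L(x,y)|^2$, respectively.

Throughout the paper we assume, for a fixed $\Theta>0$:
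\begin{enumerate}[label=(D)]
\item\label{D} (Bounded degeneracy). $\beta\varrho^{2/3}\le\Theta$.
\end{enumerate}
The letters $c,C$ denote positive constants depending only on $q$ and $\Theta$. The symbols $O(\cdot)$ and $o(\cdot)$, when they refer to $L\to\infty$, may depend on all other parameters but not on the configuration. The following proposition is also proved in the appendix.

\begin{proposition}\label{prop:ideal}
Let $\varrho=1$ and assume \ref{D}.

(i) We have $c\le\chi\le1$ and $\int\eta=1-\chi$. Moreover,
\[
\int|x|^2\eta\,dx\le C,\qquad \rho_L\le C,\qquad |\nabla\om(p)|\le C\beta^2e^{-\beta|p|^2/2}.
\]

(ii) As $L\to\infty$, $\chi_L\to\chi$ uniformly on $\{x\in\La:\dist(x,\partial\La)\ge\sqrt L\}$, and for $U\in L^1(\R^3)$,
\begin{gather*}
\beta\mu|\La|-\log\Xi_L=\beta f_0|\La|+O(L^2),\qquad \int_\La|\rho_L-1|=O(L^2),\\
\iint_{\La^2}U(x-y)\eta_L(x,y)\,dx\,dy=|\La|\int U\eta+o(|\La|).
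\end{gather*}
\end{proposition}

\subsection{Free energy of the electron gas}\label{sec:fe}
As in \cite{Sei}, we define
\[
Z_L=\Tr e^{-\beta H},\qquad f(\beta,\varrho,\alpha)=-\lim_{L\to\infty}\frac{\log Z_L}{\beta|\La|},
\]
with the trace taken over the Fock space. The limit exists, and it equals the free energy of the neutral canonical ensemble \cite{LN}. Our proof does not use these two facts, since we bound the upper and lower limits separately.

\begin{theorem}[Debye--H\"uckel law]\label{thm:main}
For all $q\ge1$ and $\Theta>0$ there are $t_0,C>0$ with the following property. If \ref{D} holds and $t=\beta\alpha\varrho^{1/3}\le t_0$, then
\[
-C\varrho\,t^{19/12}\ \le\ \beta f(\beta,\varrho,\alpha)-\Big(\beta f_0-\beta\alpha e_{\rm x}-\frac{\ka^3}{12\pi}\Big)\ \le\ C\varrho\,t^{5/3}.
\]
\end{theorem}

\begin{remark}
By Proposition \ref{prop:ideal}(i) and scaling, $\ka^3$ is comparable to $\varrho t^{3/2}$. The relative error in \eqref{eq:pred} is therefore $O(t^{1/12})$. We do not expect the exponents to be optimal, as the formal expansion continues at order $\varrho t^2$. The constants depend on $\Theta$, so the theorem says nothing about the ground state.
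\end{remark}

\subsection{Debye screening}\label{sec:screen}
Let $\inn\cdot_L$ be the expectation in the Gibbs state $Z_L^{-1}e^{-\beta H}$. Since $W_V\ge-C_Ln$ for a constant $C_L$, the particle number has all moments in this state. The \emph{static structure factor} is
\[
\cS_L(k)=\frac1{|\La|}\Big\langle\Big|\int e^{-ik\cdot x}d\xi(x)\Big|^2\Big\rangle_L .
\]
For the ideal gas in infinite volume, the corresponding function tends to $\chi$ as $k\to0$. We call a real, even Schwartz function $\psi$ \emph{admissible} if
\begin{equation}\label{eq:adm}
|\psi(x)|\le e^{-|x|^2},\qquad|\hat\psi(k)|\le e^{-|k|^2/16}.
\end{equation}

\begin{theorem}[Debye screening]\label{thm:screen}
Under the assumptions of Theorem \ref{thm:main}, every admissible $\psi$ satisfies
\[
\limsup_{L\to\infty}\bigg|\int\hat\psi(k)\Big(\frac{\cS_L(\ka k)}{\chi}-\frac{|k|^2}{1+|k|^2}\Big)dk\bigg|\le Ct^{1/24}.
\]
\end{theorem}

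\begin{corollary}
For every $\varphi\in C_c(\R^3)$, uniformly under \ref{D},
\[
\lim_{t\to0}\limsup_{L\to\infty}\bigg|\int\varphi(k)\Big(\frac{\cS_L(\ka k)}{\chi}-\frac{|k|^2}{1+|k|^2}\Big)dk\bigg|=0 .
\]
\end{corollary}

\begin{proof}
For each monomial $P$ of even degree, $P(k)e^{-|k|^2/8}$ is a multiple of the Fourier transform of an admissible function. Monomials of odd degree contribute zero, since $\cS_L$ is even. Suppose the claim fails. By a diagonal argument, there is a sequence of parameters and box sizes along which the integral above stays away from zero, while all moments of the positive measures $e^{-|k|^2/8}\chi^{-1}\cS_L(\ka k)\,dk$ converge to those of $e^{-|k|^2/8}|k|^2(1+|k|^2)^{-1}dk$. The latter measure is determined by its moments. The measures therefore converge weakly, which is a contradiction.
\end{proof}

Rescaling lengths by $\varrho^{1/3}$ replaces $(\beta,\varrho,\alpha)$ by $(\beta\varrho^{2/3},1,\alpha\varrho^{-1/3})$ and leaves both theorems invariant. In Sections \ref{sec:upper} and \ref{sec:lower} we therefore assume
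\[
\varrho=1,\qquad\beta\le\Theta,\qquad t=\beta\alpha,\qquad \ka^2=4\pi\chi t .
\]
In particular $ct\le\ka^2\le Ct$. We take $t_0$ as small as needed.

\section{Upper Bound on the Free Energy}\label{sec:upper}

In this section we construct a trial state and prove the following bound.

\begin{proposition}\label{prop:upper}
We have
\[
\limsup_{L\to\infty}\Big(-\frac{\log Z_L}{|\La|}\Big)\le\beta f_0-te_{\rm x}-\frac{\ka^3}{12\pi}+C\ka^{10/3}.
\]
\end{proposition}

\subsection{The ideal gas as an average over independent variables}
Set $b=\ka^{-1/3}$, and divide momentum space into the cells $\mathcal C_{\mathbf n}=\frac{2\pi}b(\mathbf n+[-\frac12,\frac12)^3)$, $\mathbf n\in\Z^3$. Define the real function $h$ by $\hat h=b^{3/2}1_{\mathcal C_0}$. Then $\|h\|_2=1$ and $\widehat{h^2}=\tau_{2\pi/b}$. For $y\in b\Z^3$ and $j=(\mathbf n,\sigma)\in\Z^3\times\{1,\dots,q\}$, let $e_{y,j}$ be the function $e^{2\pi i\mathbf n\cdot x/b}h(x-y)$ with spin $\sigma$. For fixed $j$, these functions form an orthonormal basis of the space of states with spin $\sigma$ and momentum in $\mathcal C_{\mathbf n}$.

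Put $a_j=\inf_{\mathcal C_{\mathbf n}}\om$ and $a_j'=\inf_{\mathcal C_{\mathbf n}}(1-\om)$. Let $\zeta_j$ be independent random variables of mean zero with values in $\{-a_j,a_j'\}$, so that $\E\zeta_j^2=a_ja_j'$. On the cell $\mathcal C_{\mathbf n}$, Proposition \ref{prop:ideal}(i) gives
\[
0\le\om(p)(1-\om(p))-a_ja_j'\le\frac Cb\sup_{\mathcal C_{\mathbf n}}|\nabla\om|\le\frac Cb\beta^2e^{-\beta|p|^2/4}.
\]
Integrating in $p$, we see that there is a finite set $J$ of indices for which $v:=\sum_{j\in J}\E\zeta_j^2$ satisfies
\begin{equation}\label{eq:v}
\chi-C/b\le b^{-3}v\le\chi .
\end{equation}

Let $Y=b\Z^3\cap\La$ and $\theta(x)=\min\{1,L^{1/3}\dist(x,\La^c)\}$. For an array $\boldsymbol\zeta=(\zeta_{y,j})_{y\in Y,j\in J}$ with $\zeta_{y,j}\in[-a_j,a_j']$, define on $L^2(\La;\mathbb C^q)$
\[
\ga_{\boldsymbol\zeta}=\theta\Big(\om(-i\nabla)+\sum_{y\in Y,\,j\in J}\zeta_{y,j}|e_{y,j}\rangle\langle e_{y,j}|\Big)\theta .
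\]
This operator is trace class, and the choice of $a_j,a_j'$ ensures $0\le\ga_{\boldsymbol\zeta}\le1$. We write $\ga_0=\theta\om(-i\nabla)\theta$.

\begin{lemma}\label{lem:average}
If the $\zeta_{y,j}$ are independent and have mean zero, then $\E\,G(\ga_{\boldsymbol\zeta})=G(\ga_0)$.
\end{lemma}

\begin{proof}
A determinant is an affine function along any direction of rank one. Thus the right-hand side of \eqref{eq:wick}, with $\ga=\ga_{\boldsymbol\zeta}$, is affine in each $\zeta_{y,j}$ separately. We average over the variables one at a time.
\end{proof}

This is a variant of the Bernoulli representation of determinantal processes \cite{HKPV}. Here the vectors $\theta e_{y,j}$ need not be eigenvectors of $\ga_0$, which allows us to localize them in space.

\subsection{Construction of the trial state}
We first couple the variables at one site to a Gaussian variable. Let $\mathsf H_l$, $l\ge1$, be the orthonormal Hermite polynomials.

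\begin{lemma}\label{lem:couple}
There is a coupling of $(\zeta_j)_{j\in J}$ with a standard Gaussian variable $g$ such that $u_{j,l}=\E[\zeta_j\mathsf H_l(g)]$ and $\bar u_l=\sum_{j\in J}u_{j,l}$ satisfy
\[
b^{-3}\bar u_1^2\ge\chi-C/b,\qquad\sum_{l\ge1}\bar u_l^2\le v,\qquad\sum_{j\in J}|u_{j,l}|\le\sqrt v\quad(l\ge1).
\]
\end{lemma}

\begin{proof}
Couple $\Sigma=v^{-1/2}\sum_j\zeta_j$ with $g$ by quantiles, and then sample $(\zeta_j)$ conditionally on $\Sigma$. The $L^1$ Berry--Esseen theorem \cite[Chapter 4]{CGS} states that
\[
\E|\Sigma-g|\le Cv^{-3/2}\sum_j\E|\zeta_j|^3 .
\]
Since $|\zeta_j|\le1$, the right-hand side is at most $Cv^{-1/2}$, and $\E\Sigma^4\le3+1/v$. By H\"older's inequality and \eqref{eq:v},
\[
2-2\E[\Sigma g]=\E(\Sigma-g)^2\le(\E|\Sigma-g|)^{2/3}(\E|\Sigma-g|^4)^{1/3}\le C/b .
\]
As $\bar u_1=\sqrt v\,\E[\Sigma g]$, the first claim follows. The second is Bessel's inequality. For the third, choose signs such that $\sum_j|u_{j,l}|=\E[(\sum_j\pm\zeta_j)\mathsf H_l(g)]$, and apply the Cauchy--Schwarz inequality.
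\end{proof}

Next we introduce the Debye correlations. Fix an even function $\vartheta\in C_c^\infty((-\pi,\pi)^3)$ with $0\le\vartheta\le1$ and $\vartheta=1$ on the unit ball. For $k\in\R^3$ and $y\in b\Z^3$, set
\begin{gather*}
r(k)=\vartheta(bk)\frac{\ka^2}{|k|^2+\ka^2},\qquad \bar r=b^3\int r\dk,\\
R(y)=b^3\int_{\mathcal C_0}\big(1+\bar r-r(k)\big)e^{ik\cdot y}\dk .
\end{gather*}
Then $R$ is a summable covariance function with strictly positive spectral density, and $R(0)=1$. Moreover, using Parseval's identity for the last bound,
\begin{equation}\label{eq:R}
\max_{y\neq0}|R(y)|\le\bar r\le C\ka^2b^2\le\tfrac12,\qquad\sum_{y\ne0}R(y)^2\le b^3\int r^2\dk\le Cb^3\ka^3 .
\end{equation}
Let $(g_y)_{y\in Y}$ be a centered Gaussian vector with covariance matrix $R_Y=(R(y-y'))_{y,y'\in Y}$. Given this vector, sample $(\zeta_{y,j})_{j\in J}$ independently for each $y$, from the conditional law in Lemma \ref{lem:couple} with $g=g_y$. The trial state is
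\[
\Gamma=\E\,G(\ga_{\boldsymbol\zeta}).
\]
Since $R(0)=1$, the variables at any one site are still independent and centered. In particular, the one-particle density matrix of $\Gamma$ is exactly $\ga_0$. For distinct sites, Mehler's formula gives
\begin{equation}\label{eq:mehler}
\E[\zeta_{y,j}\zeta_{y',j'}]=\sum_{l\ge1}R(y-y')^l\,u_{j,l}u_{j',l}.
\end{equation}

\subsection{Entropy and energy of the trial state}

\begin{lemma}\label{lem:entropy}
We have $\displaystyle\limsup_{L\to\infty}|\La|^{-1}\cH(\Gamma\|G(\ga_0))\le\frac{\ka^3}{24\pi}+C\ka^{10/3}$.
\end{lemma}

\begin{proof}
If the $g_y$ were independent, the same construction would produce $G(\ga_0)$, by Lemma \ref{lem:average}. The data processing inequality \cite{Lin} therefore bounds $\cH(\Gamma\|G(\ga_0))$ by the relative entropy of the two Gaussian laws. As $R(0)=1$, this equals $-\frac12\log\det R_Y$. Proposition \ref{prop:ber} with $\Phi=-\log$ gives
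\[
-\log\det R_Y\le-|Y|\,b^3\int_{\mathcal C_0}\log(1+\bar r-r)\dk .
\]
We have $|Y|b^3/|\La|\to1$. Since $1+\bar r-r\ge(1+\bar r)(1-r)$ and $\log(1+\bar r)\ge\bar r-\bar r^2$,
\[
-\frac12\int_{\mathcal C_0}\log(1+\bar r-r)\dk\le\frac12\int\big(-r-\log(1-r)\big)\dk+\frac{\bar r^2}{b^3}.
\]
The last term is at most $C\ka^4b\le C\ka^{10/3}$. The integrand on the right increases with $r$, so the integral term is at most
\[
\frac{\ka^3}{4\pi^2}\int_0^\infty\Big(\log(1+u^{-2})-\frac1{1+u^2}\Big)u^2\,du=\frac{\ka^3}{24\pi}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:energy}
We have $\displaystyle\limsup_{L\to\infty}|\La|^{-1}\,t\Tr(W_V\Gamma)\le-te_{\rm x}-\frac{\ka^3}{8\pi}+C\ka^{10/3}$.
\end{lemma}

\begin{proof}
\emph{Step 1: the thermodynamic limit.} Let $D(f,f')=\iint V(x-x')\overline{f(x)}f'(x')\,dx\,dx'$. With spins summed,
\[
\Tr(W_VG(\ga))=\tfrac12D(\rho_\ga-1_\La,\rho_\ga-1_\La)-\tfrac12\iint V(x-x')|\ga(x,x')|^2\,dx\,dx' .
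\]
For $\ga=\ga_0$ the density is $\theta^2$. By the Hardy--Littlewood--Sobolev inequality, the first term is at most $C\|1_\La-\theta^2\|_{6/5}^2=O(L^{25/9})$. The second term is $-e_{\rm x}|\La|+o(|\La|)$.

The expression above is quadratic in $\ga$, and $\E\ga_{\boldsymbol\zeta}=\ga_0$. Writing $i=(y,j)$ and $i'=(y',j')$, we obtain
\begin{equation}\label{eq:quad}
\Tr(W_V\Gamma)-\Tr(W_VG(\ga_0))=\frac12\sum_{i,i'}\E[\zeta_i\zeta_{i'}]\,(D^\theta_{ii'}-X^\theta_{ii'}),
\end{equation}
where
\[
D^\theta_{ii'}=D(\theta^2|e_i|^2,\theta^2|e_{i'}|^2),\qquad X^\theta_{ii'}=D(\theta^2\,\bar e_i\cdot e_{i'},\theta^2\,\bar e_i\cdot e_{i'}).
\]
The terms with $y=y'$ vanish: either $j\ne j'$ and the variables are independent, or $i=i'$ and $D^\theta_{ii}=X^\theta_{ii}$. When $\theta$ is replaced by $1$, we denote the two integrals by $D_{y-y'}$ and $X_{jj'}(y-y')$. Thus
\[
D_y=\int\hat V\,\tau_{2\pi/b}^2\,e^{ik\cdot y}\dk,\qquad0\le D_y\le D_0\le C/b .
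\]
By the Cauchy--Schwarz inequality, $0\le X^\theta_{ii'}\le D^\theta_{ii'}\le D_0$. For fixed $y-y'$, both integrals tend to their values at $\theta=1$ as $y$ moves away from $\partial\La$, by dominated convergence. Since $R$ is summable, \eqref{eq:mehler} shows that \eqref{eq:quad}, divided by $|\La|$, converges to $\frac12(E_1+E_2-E_3)$, where
\begin{gather*}
E_1=\frac{\bar u_1^2}{b^3}\sum_{y\ne0}R(y)D_y,\qquad E_2=\frac1{b^3}\sum_{l\ge2}\bar u_l^2\sum_{y\ne0}R(y)^lD_y,\\
E_3=\frac1{b^3}\sum_{l\ge1}\sum_{j,j'}u_{j,l}u_{j',l}\sum_{y\ne0}R(y)^lX_{jj'}(y).
\end{gather*}

\emph{Step 2: the error terms.} By Lemma \ref{lem:couple}, \eqref{eq:v} and \eqref{eq:R}, we have $|E_2|\le Cb^2\ka^3$. For $E_3$, let $j'=(\mathbf n',\sigma')$ and recall that $\sum_y|e_{y,j'}\rangle\langle e_{y,j'}|$ projects onto spin $\sigma'$ and momenta in $\mathcal C_{\mathbf n'}$. In Fourier variables this gives
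\[
\sum_yX_{jj'}(y)\le\sup_p\int_{\mathcal C_{\mathbf n'}}\hat V(p-k)\dk\le C/b .
\]
Since $X_{jj'}(y)\ge0$, the last bound of Lemma \ref{lem:couple} yields $|E_3|\le Cb^{-4}v\sum_{l\ge1}\bar r^{\,l}\le C\ka^2b$.

\emph{Step 3: the main term.} We have $\sum_{y\ne0}R(y)e^{ik\cdot y}=\bar r-r^{\rm per}(k)$, where $r^{\rm per}\ge r$ is the periodization of $r$. Also $1-\tau_{2\pi/b}(k)^2\vartheta(bk)\le C(b|k|)^{1/2}$. Hence
\begin{align*}
\sum_{y\ne0}R(y)D_y&\le\bar rD_0-\int\frac{4\pi}{|k|^2}\,\frac{\ka^2}{|k|^2+\ka^2}\big(1-C(b|k|)^{1/2}\big)\dk\\
&\le C\ka^2b-\ka+C\ka(b\ka)^{1/2}\le-\ka+C\ka^{4/3}.
\end{align*}
The right-hand side is negative, so Lemma \ref{lem:couple} gives $E_1\le-\chi\ka+C\ka^{4/3}$. Together with Step 2, $E_1+E_2-E_3\le-\chi\ka+C\ka^{4/3}$. It remains to note that $t\chi\ka/2=\ka^3/(8\pi)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
A direct computation, and Proposition \ref{prop:ber} with $\Phi=-\mathsf s$, give
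\[
\Tr(-\Delta_\La\ga_0)=\|\theta\|_2^2\,q\int|p|^2\om\dpp+\|\nabla\theta\|_2^2,\qquad\Tr\mathsf s(\ga_0)\ge\|\theta\|_2^2\,q\int\mathsf s(\om)\dpp .
\]
The entropy is finite because the kinetic energy is. Since $\|\nabla\theta\|_2^2=O(L^{7/3})$ and $\|\theta\|_2^2/|\La|\to1$, Gibbs' variational principle and \eqref{eq:ent-id} yield
\[
-\log Z_L\le\beta\Tr(H\Gamma)-S(\Gamma)\le\beta f_0|\La|+\cH(\Gamma\|G(\ga_0))+t\Tr(W_V\Gamma)+o(|\La|).
\]
We conclude by Lemmas \ref{lem:entropy} and \ref{lem:energy}, as $\frac1{24\pi}-\frac1{8\pi}=-\frac1{12\pi}$.
\end{proof}

\section{Lower Bound on the Free Energy (Proof of Theorems \ref{thm:main} and \ref{thm:screen})}\label{sec:lower}

To obtain both theorems at once, we perturb the interaction on the scale $\ka^{-1}$. For an admissible $\psi$ and $|s|\le\frac12$, set $\psi_\ka(x)=\ka\psi(\ka x)$ and
\[
Z_L(s)=\Tr\exp\Big(-\beta H-\frac{st}2\inn{\xi,\psi_\ka\xi}\Big).
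\]
In this section $\Phi(a)=a-\log(1+a)$ for $a\ge0$. This function is increasing and convex, with $\Phi''\le1$, and $\Phi(\lambda a)\le\lambda^2\Phi(a)$ for $\lambda\ge1$. Define
\[
I(s)=\frac12\int\Phi\Big(\frac1{|k|^2}+\frac{s\hat\psi(k)}{4\pi}\Big)\dk .
\]
By \eqref{eq:adm}, the argument of $\Phi$ lies in $[0,2|k|^{-2}]$. Hence $I(s)\le4I(0)$, and an integration by parts gives $I(0)=1/(12\pi)$.

\begin{proposition}\label{prop:lower}
For every admissible $\psi$ and $|s|\le\frac12$,
\[
\liminf_{L\to\infty}\Big(-\frac{\log Z_L(s)}{|\La|}\Big)\ge\beta f_0-te_{\rm x}+\ka^3\Big(\frac{s\psi(0)}{8\pi}-I(s)\Big)-C\ka^{19/6}.
\]
\end{proposition}

\subsection{Set up of the exponential integral}
From now on $\E$ is the expectation for the determinantal process $\PP_{\om_L}$. Consider the function of the positions
\[
\cU=tW_V+\frac{st}2\inn{\xi,\psi_\ka\xi}+\beta\mu\,\xi(\La).
\]
The operator in the exponent of $Z_L(s)$ is $-\beta\dG(-\Delta_\La-\mu)-\beta\mu|\La|-\cU$. The Golden--Thompson inequality \cite[Chapter 8]{Sim}, applied in each $n$-particle sector, and Proposition \ref{prop:ideal}(ii) give
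\begin{equation}\label{eq:GT}
-\log Z_L(s)\ge\beta f_0|\La|-\log\E\,e^{-\cU}+O(L^2).
\end{equation}
Through Gibbs' variational principle, this step is the data processing inequality for the measurement of the positions.

We use the parameters
\begin{equation}\label{eq:param}
\eps=\ka^{1/6}\le\tfrac14,\qquad m=\eps\ka,\qquad K=\eps^{-2}\ka,\qquad\ell=M\eps^{-4}\ka^{-1},
\end{equation}
where $M=M(q,\Theta)\ge1$ is fixed in Section \ref{sec:verify}. Starting from
\[
V(x)=\frac2{\sqrt\pi}\int_0^\infty e^{-u^2|x|^2}du,\qquad\hat V(k)=2\pi\int_0^\infty u^{-3}e^{-|k|^2/(4u^2)}du,
\]
we write $V=V_1+V_2+V_3$, where the three terms come from $u\in(0,m)$, $(m,K)$ and $(K,\infty)$. Each term is nonnegative and has a nonnegative Fourier transform. Keeping only $u\in(\ka/2,\ka)$ in $V_2$, and only $u\in(2\ka,4\ka)$ in $\hat V_2$, we find
\[
V_2(x)\ge\tfrac12\ka e^{-\ka^2|x|^2},\qquad\hat V_2(k)\ge\tfrac12\ka^{-2}e^{-|k|^2/(16\ka^2)} .
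\]
By \eqref{eq:adm}, the function $w=V_2+s\psi_\ka$ therefore satisfies
\begin{equation}\label{eq:w}
0\le w\le2V_2,\qquad0\le\hat w\le\hat V+s\hat\psi_\ka .
\end{equation}
Set $U=V_3+(1-\tau_\ell)w\ge0$ and $v_0=V_1(0)+V_2(0)=2K/\sqrt\pi$. Since $(1-\tau_\ell)w$ vanishes at the origin,
\begin{equation}\label{eq:split}
\cU=\Big[\frac t2\inn{\xi,V_1\xi}+\beta\mu\,\xi(\La)\Big]+A+tW_U-\frac t2v_0n,\qquad A:=\frac t2\inn{\xi,\tau_\ell w\,\xi}.
\end{equation}

The bracket is bounded below by $-O(L^2)$. To see this, write $V_1=\mathsf g*V*\mathsf g$, where $\mathsf g$ is a Gaussian probability density of width of order $m^{-1}$. Let $\varphi_L=\varphi(\cdot/L)$, where $\varphi\in C_c^\infty(\R^3)$ equals $1$ on $[0,1]^3$. The Cauchy--Schwarz inequality in Fourier space gives
\[
\Big|\int\mathsf g*\varphi_L\,d\xi\Big|^2\le C\|\nabla\varphi_L\|_2^2\,\inn{\xi,V_1\xi}\le CL\inn{\xi,V_1\xi}.
\]
On $\La$ we have $|\mathsf g*\varphi_L-1|\le C/(mL)$, and the total variation of $\xi$ is at most $|\xi(\La)|+2|\La|$. For large $L$ it follows that $|\xi(\La)|\le C(L\inn{\xi,V_1\xi})^{1/2}+CL^2/m$, which proves the claim.

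\subsection{A concentration inequality for exponential integrals}
To handle $W_U$ we return to the general setting of Section \ref{sec:qf}. Let $U:\Pi^2\to[0,\infty]$ be symmetric and measurable, and assume:
\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} (Row bound). $\int U(x,y)\rho_\ga(y)\,d\nu(y)\le B_1$ for all $x\in\Pi$.
\item\label{U2} (Hilbert--Schmidt bound). $\iint U(x,y)^2\rho_\ga(x)\rho_\ga(y)\,d\nu(x)d\nu(y)\le B_2^2$.
\end{enumerate}
For a finite configuration $(x_i)$ in $\Pi$, define
\begin{equation}\label{eq:F}
\begin{split}
F_U={}&\sum_{i<j}U(x_i,x_j)-\sum_i\int U(x_i,y)\rho_\ga(y)\,d\nu(y)\\
&+\frac12\iint U(x,y)\big(\rho_\ga(x)\rho_\ga(y)+|\ga(x,y)|^2\big)\,d\nu(x)d\nu(y).
\end{split}
\end{equation}
Then $\E_\ga F_U=0$, and the change of $F_U$ under the addition of a fixed point also has mean zero. The second difference under the addition of two points is $U$. These are the analogues of the cancellation and second-order difference conditions of \cite{LZ}. The next lemma is proved in Section \ref{sec:conc}.

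\begin{lemma}\label{lem:conc}
There are universal constants $c_*,C_*>0$ such that, if \ref{U1} and \ref{U2} hold with $B_1\le c_*$, then
\[
\log\E_\ga\,e^{-F_U}\le C_*B_2^2 .
\]
\end{lemma}

\begin{remark}
Let $B_1$ be arbitrary. Apply the lemma to $\lambda U$ with $\lambda\le c_*/B_1$, use Gibbs' variational principle and data processing, and optimize in $\lambda$. For every state $\Gamma$ with $\cH=\cH(\Gamma\|G(\ga))<\infty$, this gives
\[
\Tr(F_U\Gamma)\ge-C\big(B_1\cH+B_2\sqrt{\cH}\big)
\]
with a universal $C$. This is a correlation estimate of the type introduced in \cite{Sei}. It requires no decay or regularity of the kernel of $\ga$.
\end{remark}

\subsection{Verification of Conditions \ref{U1}--\ref{U2}}\label{sec:verify}
We apply Lemma \ref{lem:conc} with $\ga=\om_L$ and the spin-independent kernel $\eps^{-1}tU(x-y)$, where $U$ is the function in \eqref{eq:split}. By scaling,
\[
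\|V_3\|_1\le CK^{-2},\qquad\|V_3\|_2^2\le CK^{-1},\qquad\int|x|V_2\,dx\le Cm^{-3},\qquad\|V_2\|_2^2\le Cm^{-1}.
\]
Since $1-\tau_\ell(x)\le\sqrt3|x|/\ell$, \eqref{eq:w} gives $(1-\tau_\ell)w\le C/\ell$ and $\|(1-\tau_\ell)w\|_1\le C/(\ell m^3)$. Using \eqref{eq:param}, with $C$ independent of $M$,
\begin{equation}\label{eq:Unorms}
\frac t\eps\|U\|_1\le C\Big(\eps^3+\frac1M\Big),\qquad\frac{t^2}\eps\|U\|_2^2\le\frac{C\ka^4}\eps\Big(\frac1K+\frac1{\ell^2m^3}\Big)\le C\eps\ka^3 .
\end{equation}
Recall that $\rho_L\le C$. If $M$ is large and $t_0$ is small, then \ref{U1} holds with $B_1\le c_*$, and \ref{U2} holds with $B_2^2=C\ka^3|\La|$. Therefore
\begin{equation}\label{eq:short}
\eps\log\E\,e^{-tF_U/\eps}\le C\eps\ka^3|\La| .
\end{equation}

Next we compare $W_U$ with $F_U$. Let $d_L=\rho_L-1_\La$ and $\xi'=\sum_i\delta_{x_i}-\rho_L\,dx$, so that $\xi=\xi'+d_L\,dx$. Then
\[
W_U=F_U-\frac12\iint U(x-y)\eta_L(x,y)\,dx\,dy+\int U*d_L\,d\xi'+\frac12\int d_L\,(U*d_L)\,dx .
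\]
Proposition \ref{prop:ideal} now yields
\begin{equation}\label{eq:WF}
tW_U-\frac t2v_0n=tF_U+\int g\,d\xi'-\frac t2\Big(v_0+\int U\eta\Big)|\La|+o(|\La|),\qquad g:=tU*d_L-\frac t2v_0 .
\end{equation}
By \eqref{eq:Unorms}, $\|g\|_\infty/\eps\le C(\eps^3+M^{-1}+\ka^3\eps^{-3})$. We fix $M$ so large that, for small $t_0$, this is at most $1$ and \eqref{eq:short} holds. Since $\|U*d_L\|_2^2=O(L^2)$, \eqref{eq:lin} gives
\begin{equation}\label{eq:linear}
\eps\log\E\exp\Big(-\frac1\eps\int g\,d\xi'\Big)\le\frac{Ct^2K^2}\eps|\La|+O(L^2)\le C\eps\ka^3|\La|+O(L^2).
\end{equation}

\subsection{The Gaussian integral}
It remains to treat the term $A$ of \eqref{eq:split}. We combine the sliding method of \cite{CLY} with the sine-Gordon transformation \cite{Sie}. The bound \eqref{eq:char} then reduces the problem to a classical charge-symmetric gas, of the kind studied in \cite{Ken}, in a single cube.

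\begin{lemma}\label{lem:gauss}
We have
\[
\limsup_{L\to\infty}\frac{1-2\eps}{|\La|}\log\E\,e^{-A/(1-2\eps)}\le-\frac t2\chi w(0)+\ka^3I(s)+C\eps\ka^3 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to one cube.} Put $t'=t/(1-2\eps)$. Tile $\R^3$ by half-open cubes $Q$ of side $\ell$, shifted by a uniformly random vector. The probability that $x$ and $y$ lie in the same cube is $\tau_\ell(x-y)$. Thus $A/(1-2\eps)$ is the average over the shift of
\[
A'=\frac{t'}2\sum_Q\inn{1_Q\xi,w\,1_Q\xi}.
\]
By Jensen's inequality, it suffices to bound $\E e^{-A'}$ uniformly in the shift.

Let $\phi$ be a centered Gaussian field that has covariance $t'w(x-y)$ within each cube and is independent in different cubes. Such a field exists, and is continuous in each cube, because $w$ is a Schwartz function with $\hat w\ge0$. Denote its law and expectation by $\mathbf P$ and $\mathbf E$. Then $e^{-A'}=\mathbf E\exp(i\int\phi\,d\xi)$. The background contributes only a phase, so \eqref{eq:char} gives
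\[
\E\,e^{-A'}\le\prod_Q\mathbf E\exp\Big(-\int_{Q\cap\La}\chi_L(1-\cos\phi)\,dx\Big).
\]
Each factor is at most $1$. We keep only the cubes inside $\La$ at distance at least $\sqrt L$ from $\partial\La$. Proposition \ref{prop:ideal}(ii) gives, uniformly in the shift,
\begin{equation}\label{eq:onecube}
\log\E\,e^{-A'}\le\frac{|\La|}{\ell^3}\log\mathcal J+o(|\La|),\qquad\mathcal J:=\mathbf E\exp\Big(-\chi\int_Q(1-\cos\phi)\,dx\Big).
\end{equation}

\emph{Step 2: large fields.} Let $T\ge0$ be the operator on $L^2(Q)$ with kernel $\chi t'w(x-y)$. By \eqref{eq:param},
\[
\Tr T=\chi t'w(0)\ell^3\le CtK\ell^3\le C\eps^{-14}.
\]
We use the Gaussian concentration inequality \cite{Led} in $L^4(Q)$:
\[
\mathbf P\big(\|\phi\|_4\ge\mathbf E\|\phi\|_4+\lambda\big)\le e^{-\lambda^2/(2\sigma^2)},\qquad\sigma^2=\sup_{\|f\|_{4/3}\le1}\mathbf E\Big(\int_Qf\phi\Big)^2 .
\]
By Young's inequality, $\sigma^2\le t'\|w\|_2\le C\ka^2m^{-1/2}=C\eps^{17/2}$. Let $\delta=M'\eps\ka^3$, where $M'\ge1$ is a constant, and note that $\delta\ell^3\ge M'\eps^{-11}$. For small $t_0$,
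\[
\mathbf E\|\phi\|_4^4=3(t'w(0))^2\ell^3\le C\ka^6\eps^{-4}\ell^3\le\delta\ell^3/16 .
\]
Taking $\lambda=\frac12(\delta\ell^3)^{1/4}$ and fixing $M'=M'(q,\Theta)$ large enough, we obtain
\begin{equation}\label{eq:large}
\mathbf P\big(\|\phi\|_4^4>\delta\ell^3\big)\le\exp\big(-c\sqrt{M'}\,\eps^{-14}\big)\le e^{-\frac12\Tr T}\le\det(1+T)^{-1/2}.
\end{equation}

\emph{Step 3: small fields.} We have $1-\cos\phi\ge\phi^2/2-\phi^4/24$ and $\mathbf E\exp(-\frac\chi2\int_Q\phi^2)=\det(1+T)^{-1/2}$. Together with \eqref{eq:large}, this gives $\mathcal J\le2e^{\delta\ell^3}\det(1+T)^{-1/2}$, that is,
\[
\log\mathcal J\le\log2+\delta\ell^3-\tfrac12\Tr T+\tfrac12\Tr\Phi(T).
\]
By Proposition \ref{prop:ber}, \eqref{eq:w} and $\ka^2=4\pi\chi t$,
\[
\frac{\Tr\Phi(T)}{2\ell^3}\le\frac12\int\Phi(\chi t'\hat w)\dk\le\frac{1}{2(1-2\eps)^2}\int\Phi\big(\chi t(\hat V+s\hat\psi_\ka)\big)\dk=\frac{\ka^3I(s)}{(1-2\eps)^2}.
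\]
We insert these bounds into \eqref{eq:onecube}. The lemma follows, since $(1-2\eps)t'=t$, $I(s)\le C$ and $\ell^{-3}\le\eps\ka^3$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
By \eqref{eq:split} and \eqref{eq:WF},
\[
\cU\ge A+tF_U+\int g\,d\xi'-\frac t2\Big(v_0+\int U\eta\Big)|\La|-o(|\La|).
\]
Apply H\"older's inequality with exponents $(1-2\eps)^{-1},\eps^{-1},\eps^{-1}$. Lemma \ref{lem:gauss}, \eqref{eq:short} and \eqref{eq:linear} give
\begin{equation}\label{eq:almost}
\limsup_{L\to\infty}\frac{\log\E\,e^{-\cU}}{|\La|}\le\frac t2\Big(v_0+\int U\eta-\chi w(0)\Big)+\ka^3I(s)+C\eps\ka^3 .
\end{equation}
We have $(V_1+V_2)(x)\ge v_0-CK^3|x|^2$ and $(1-\tau_\ell)w\le C/\ell$. By Proposition \ref{prop:ideal}(i),
\[
\int U\eta\le2e_{\rm x}-v_0(1-\chi)+CK^3+C/\ell .
\]
Moreover, $w(0)=v_0-2m/\sqrt\pi+s\ka\psi(0)$. The terms containing $v_0$ cancel, and so
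\[
\frac t2\Big(v_0+\int U\eta-\chi w(0)\Big)\le te_{\rm x}-\ka^3\frac{s\psi(0)}{8\pi}+Ct\big(m+K^3+\ell^{-1}\big).
\]
By \eqref{eq:param}, the last term is at most $C\eps\ka^3=C\ka^{19/6}$. We conclude by \eqref{eq:GT} and \eqref{eq:almost}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Proposition \ref{prop:upper} with Proposition \ref{prop:lower} at $s=0$, and use $\ka^2\le Ct$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:screen}]
Set
\[
y_L=\frac1{8\pi}\int\hat\psi(k)\frac{\cS_L(\ka k)}\chi\dk,\qquad y_*=\frac1{8\pi}\int\hat\psi(k)\frac{|k|^2}{1+|k|^2}\dk .
\]
The expectation of $\frac t2\inn{\xi,\psi_\ka\xi}$ in the Gibbs state equals $\ka^3|\La|y_L$. Gibbs' variational principle therefore gives
\[
s\ka^3|\La|\,y_L\ge-\log Z_L(s)+\log Z_L .
\]
Since $\Phi'(|k|^{-2})=(1+|k|^2)^{-1}$ and $\Phi''\le1$, Taylor's formula yields
\[
\frac{s\psi(0)}{8\pi}-I(s)+I(0)\ge sy_*-Cs^2 .
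\]
Propositions \ref{prop:upper} and \ref{prop:lower} now imply $\liminf_{L\to\infty}s(y_L-y_*)\ge-Cs^2-C\eps$. Choosing $s=\pm\sqrt\eps$, we obtain $\limsup_{L\to\infty}|y_L-y_*|\le C\sqrt\eps\le Ct^{1/24}$.
\end{proof}

\section{Concentration Inequality (Proof of Lemma \ref{lem:conc})}\label{sec:conc}

We realize the exponential integral as the squared norm of a vector in Fock space, and compare $F_U$ with the number of particles and holes. The operator estimates are of the kind used in \cite{BPS}. Interpolation with an exponential weight in the number of excitations was used for Bose gases in \cite{KRS}.

\begin{proof}[Proof of Lemma \ref{lem:conc}]
\emph{Step 1: reductions.} By Fatou's lemma, applied to $\min\{U,N\}$ as $N\to\infty$, we may assume that $U$ is bounded.

Next let $\ga_N=\sum_{j\le N}\lambda_j|u_j\rangle\langle u_j|$. Conditions \ref{U1}--\ref{U2} hold for $\ga_N$ with the same constants, and the functions \eqref{eq:F} defined with $\ga_N$ converge pointwise to $F_U$. The law $\PP_\ga$ is obtained by selecting each $u_j$ independently with probability $\lambda_j$, and then taking the determinantal process of the projection onto the selected vectors \cite{HKPV}. Hence $\PP_{\ga_N}\to\PP_\ga$ in total variation. By Fatou's lemma again, we may assume that $\ga$ has finite rank $N$.

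Now adjoin to $\Pi$ new points $1,\dots,N$ with counting measure, and extend $U$ by zero. The functions $\sqrt{\lambda_j}\,u_j+\sqrt{1-\lambda_j}\,1_{\{j\}}$ are orthonormal, and the projection onto their span has kernel $\ga$ on the original space. The law of $F_U$ is unchanged. We may thus assume that $\ga$ is a projection of rank $N$.

Finally, discard the set $\{\rho_\ga=0\}$, replace $\nu$ by $\rho_\ga\nu$, and divide the kernel by $\sqrt{\rho_\ga(x)\rho_\ga(y)}$. We then have
\[
\ga(x,x)=1,\qquad|\ga(x,y)|\le1 .
\]
All integrals below are with respect to $\nu$. Let $\Omega\in\bigwedge^NL^2(\nu)$ be the Slater determinant associated with $\ga$. The function $F_U$ is a bounded multiplication operator on this space, and
\[
\E_\ga\,e^{-F_U}=\|e^{-F_U/2}\Omega\|^2 .
\]

\emph{Step 2: particles and holes.} Split the annihilation field as $a_x=b_x+c_x^*$, where $c_x^*=a(\ga(\cdot,x))$. Then $b_x\Omega=c_x\Omega=0$ and $\|c_x\|=1$, and $b_x$ anticommutes with $c_y$ and $c_y^*$. The operator
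\[
\cN=\int(b_x^*b_x+c_x^*c_x)
\]
is bounded on $\bigwedge^NL^2(\nu)$ and annihilates $\Omega$. Let colons denote normal ordering with respect to $b$ and $c$. By Wick's theorem,
\begin{equation}\label{eq:normal}
F_U=\frac12\iint U(x,y)\,{:}\,a_x^*a_x\,a_y^*a_y\,{:}\ -\iint U(x,y)\ga(x,y)\,{:}\,a_x^*a_y\,{:}\,.
\end{equation}
Here the direct contractions and the constants have been cancelled by the second and third terms of \eqref{eq:F}. Inserting $a=b+c^*$ gives $16$ quartic and $4$ quadratic monomials. One of them is
\[
\cQ=\frac12\iint U(x,y)\,b_x^*b_y^*b_yb_x\ge0,
\]
which commutes with $\cN$. We call the others $R_1,\dots,R_{19}$. Each $R_j$ preserves the particle number and changes $\cN$ by a fixed integer $k_j$ with $|k_j|\le4$.

\emph{Step 3: form bounds.} For $\Psi\in\bigwedge^NL^2(\nu)$, write $\inn{O}=\inn{\Psi,O\Psi}$. We claim that for each $j$,
\begin{equation}\label{eq:form}
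|\inn{R_j}|\le B_1\inn\cN+\big(2B_1\inn\cQ\inn\cN\big)^{1/2}+B_2\|\Psi\|\inn\cN^{1/2}.
\end{equation}
Set $\mathsf n(x)^2=\|b_x\Psi\|^2+\|c_x\Psi\|^2$, so that $\int\mathsf n^2=\inn\cN$. Up to signs, adjoints and the exchange of $x$ and $y$, there are four cases.

(a) \emph{The monomial $b_x^*b_y^*c_y^*b_x$ (four terms).} By the Cauchy--Schwarz inequality and \ref{U1}, its contribution is at most
\[
\iint U(x,y)\,\|b_yb_x\Psi\|\,\|b_x\Psi\|\le(2\inn\cQ)^{1/2}(B_1\inn\cN)^{1/2}.
\]

(b) \emph{The monomial $b_x^*c_x^*b_y^*c_y^*$ (two terms).} Let $U_x$ denote multiplication by $U(x,\cdot)$, and put $O_x=(1-\ga)U_x\ga$. Then $T_x^*:=\int U(x,y)b_y^*c_y^*\,d\nu(y)=\dG(O_x)$, and the contribution is at most $\int\|b_x\Psi\|\,\|T_x^*\Psi\|$. By the Pauli principle,
\[
[T_x,T_x^*]=\dG(O_x^*O_x-O_xO_x^*)\le\Tr O_x^*O_x\le\int U(x,y)^2\,d\nu(y).
\]
Also $\|T_x\Psi\|\le\int U(x,y)\|b_y\Psi\|\,d\nu(y)$. Schur's test, \ref{U1} and \ref{U2} give
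\[
\int\|T_x^*\Psi\|^2\le\int\|T_x\Psi\|^2+B_2^2\|\Psi\|^2\le B_1^2\inn\cN+B_2^2\|\Psi\|^2 .
\]
The contribution is therefore at most $B_1\inn\cN+B_2\|\Psi\|\inn\cN^{1/2}$.

(c) \emph{The quadratic monomial $b_x^*c_y^*$ (two terms).} The operator $\int U(x,y)\ga(x,y)c_y^*\,d\nu(y)$ has norm at most $\|U(x,\cdot)\|_{L^2(\nu)}$. The contribution is thus at most
\[
\|\Psi\|\int\|b_x\Psi\|\,\|U(x,\cdot)\|_{L^2(\nu)}\le B_2\|\Psi\|\inn\cN^{1/2}.
\]

(d) \emph{The other nine quartic and two quadratic monomials.} Each of them contains both creation and annihilation operators, and has at most one factor $b^*$ and at most one factor $b$. On each side we keep one operator, the factor $b$ if there is one, and bound the remaining factors $c$ by their norm. The expectation of the monomial is then at most $\mathsf n(z)\mathsf n(z')$ in absolute value, for some $z,z'\in\{x,y\}$. Since $|\ga(x,y)|\le1$, \ref{U1} bounds the contribution by $B_1\inn\cN$.

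This proves \eqref{eq:form}.

\emph{Step 4: interpolation.} For $\lambda\in[0,1]$, let
\[
\Psi_\lambda=e^{(1-\lambda)\cN}e^{-\lambda F_U/2}\Omega .
\]
Then $\Psi_0=\Omega$ and $\|\Psi_1\|^2=\E_\ga e^{-F_U}$. Conjugation by $e^{(1-\lambda)\cN}$ leaves $\cQ$ unchanged and multiplies $R_j$ by $e^{(1-\lambda)k_j}\le e^4$. Put $C_1=19e^4$ and take expectations in $\Psi_\lambda$. By \eqref{eq:form} and Young's inequality,
\begin{align*}
\frac d{d\lambda}\|\Psi_\lambda\|^2&=-2\inn\cN-\inn\cQ-\sum_je^{(1-\lambda)k_j}\operatorname{Re}\inn{R_j}\\
&\le-2\inn\cN-\inn\cQ+C_1\Big(B_1\inn\cN+\big(2B_1\inn\cQ\inn\cN\big)^{1/2}+B_2\|\Psi_\lambda\|\inn\cN^{1/2}\Big)\\
&\le\Big(-1+C_1B_1+\tfrac12C_1^2B_1\Big)\inn\cN+\tfrac14C_1^2B_2^2\|\Psi_\lambda\|^2 .
\end{align*}
The first term is nonpositive if $B_1\le c_*:=(C_1+C_1^2/2)^{-1}$. Gr\"onwall's inequality gives the lemma with $C_*=C_1^2/4$.
\end{proof}

\section{Some Special Cases of the Debye--H\"uckel Law}\label{sec:cases}

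We spell out Theorem \ref{thm:main} in two standard limits. In both we use
\[
\frac{\ka^3}{12\pi}=\frac{2\sqrt\pi}3(\beta\alpha\chi)^{3/2}.
\]

\subsection{The high-density limit}
This is the regime of \cite{Sei}, where the temperature is comparable to the Fermi energy. Fix $\alpha$ and $\bar\beta=\beta\varrho^{2/3}$. Let $\bar f_0,\bar e_{\rm x},\bar\chi$ be the quantities of Section \ref{sec:ideal} at inverse temperature $\bar\beta$ and density $1$.

\begin{proposition}
As $\varrho\to\infty$ with $\alpha$ and $\bar\beta$ fixed,
\[
f=\bar f_0\,\varrho^{5/3}-\alpha\bar e_{\rm x}\,\varrho^{4/3}-\frac{2\sqrt\pi}3\bar\beta^{1/2}(\alpha\bar\chi)^{3/2}\varrho^{7/6}+O\big(\varrho^{7/6-1/36}\big).
\]
\end{proposition}

\begin{proof}
By scaling, $f_0=\bar f_0\varrho^{5/3}$, $e_{\rm x}=\bar e_{\rm x}\varrho^{4/3}$ and $\chi=\bar\chi\varrho$. Apply Theorem \ref{thm:main} with $t=\bar\beta\alpha\varrho^{-1/3}$.
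\end{proof}

\subsection{The low-density limit}
Condition \ref{D} imposes no lower bound on $\beta\varrho^{2/3}$. We therefore also obtain the limiting law in its original setting of a dilute system at fixed temperature.

\begin{proposition}
As $\varrho\to0$ with $\alpha$ and $\beta$ fixed,
\[
\beta f=\varrho\log\frac{(4\pi\beta)^{3/2}\varrho}{q}-\varrho-\frac{2\sqrt\pi}3(\beta\alpha\varrho)^{3/2}+O\big(\varrho^{3/2+1/36}\big).
\]
\end{proposition}

\begin{proof}
We have $e^{\beta\mu}=(4\pi\beta)^{3/2}\varrho/q+O(\varrho^2)$. Hence $\beta f_0$ equals the first two terms up to $O(\varrho^2)$, while $e_{\rm x}=O(\varrho^2)$ and $\chi=\varrho+O(\varrho^2)$. Apply Theorem \ref{thm:main} with $t=\beta\alpha\varrho^{1/3}$.
\end{proof}

\appendix
\section{}

\subsection{Determinant and trace inequalities}

\begin{proof}[Proof of Proposition \ref{prop:det}]
For bounded complex $\mathsf z$ we have $\E_\ga\prod_i\mathsf z(x_i)=\det(1+\ga(\mathsf z-1))$. We also use $\det(1+B)\le e^{\Tr B}$, valid for self-adjoint trace class $B\ge-1$.

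With $B=\ga^{1/2}(e^g-1)\ga^{1/2}$, the left-hand side of \eqref{eq:lin} is at most $\int(e^g-1-g)\rho_\ga\,d\nu\le\int g^2\rho_\ga\,d\nu$.

For \eqref{eq:char}, let $\mathsf z=e^{i\phi}$ and $O=1-\ga+\ga\mathsf z$. Since multiplication by $\mathsf z$ is unitary,
\[
OO^*=1+\ga(\mathsf z-1)(1-\ga)+(1-\ga)(\bar{\mathsf z}-1)\ga .
\]
By cyclicity of the trace, $|\det O|^2\le\exp\Tr\big[(\ga-\ga^2)(2\cos\phi-2)\big]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ber}]
Let $u$ be a normalized eigenvector of $T^*AT$. Complete the spectral measure of $A$ in the vector $Tu$ to a probability measure by adding the mass $1-\|Tu\|^2$ at $0$. Jensen's inequality gives $\Phi(\inn{Tu,ATu})\le\inn{Tu,\Phi(A)Tu}$. Sum over an eigenbasis.
\end{proof}

\subsection{The ideal gas in a box}

\begin{proof}[Proof of Proposition \ref{prop:ideal}]
(i) The fugacity $z=e^{\beta\mu}$ is an increasing function of $\beta\varrho^{2/3}$, so $z\le C$. Thus $1-\om\ge c$, which gives $c\le\chi\le1$. Moreover, $cze^{-\beta|p|^2}\le\om\le ze^{-\beta|p|^2}$, and $\varrho=1$ forces $z\le C\beta^{3/2}$. The bound on $\nabla\om$ follows from $|\nabla\om|\le2\beta|p|\om$. By Plancherel's theorem,
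\[
\int\eta=q\int\om^2\dpp=1-\chi,\qquad\int|x|^2\eta=q\int|\nabla\om|^2\dpp\le C .
\]
Finally, $\om_L\le ze^{\beta\Delta_\La}$, and the Dirichlet heat kernel is dominated by the free one. Hence $\rho_L\le qz(4\pi\beta)^{-3/2}\le C$.

(ii) Let $\varphi(|p|^2)$ be a Schwartz function of $p$, with inverse Fourier transform $\mathsf k$. By the method of images, the kernel of $\varphi(-\Delta_\La)$ is $\sum_\iota\pm\mathsf k(x-\iota y)$, where $\iota$ runs over the group generated by the reflections in the faces of $\La$. There is one image $\iota y$ in each cube of the tiling generated by $\La$. For $\iota\neq\mathrm{id}$ we have $|x-\iota y|\ge\max\{|x-y|,\dist(x,\partial\La)\}$. Therefore, for $L\ge1$,
\[
|\varphi(-\Delta_\La)(x,y)-\mathsf k(x-y)|\le C_\varphi\,(1+\dist(x,\partial\La))^{-2}(1+|x-y|)^{-4}.
\]
All the assertions follow by applying this bound to $\om$, $\om(1-\om)$ and $\log(1+ze^{-\beta|p|^2})$.
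\end{proof}

\end{document}
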